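\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\FF{\mathbb F}\def\BB{\mathbb B}\def\MM{\mathbb M}\def\PP{\mathbb P}
\def\co{\mathcal O}\def\cc{\mathcal C}\def\cm{\mathcal M}\def\ca{\mathcal A}
\def\Ql{\overline{\mathbb Q}_\ell}\def\be{\mathbf e}
\def\ram{\mathrm{ram}}\def\Sing{\mathrm{Sing}}\def\spe{\mathrm{sp}}
\def\red{\mathrm{red}}\def\bal{\mathrm{bal}}\def\T{\mathrm T}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Supersingular loci and Igusa curves]{Supersingular loci and points on elliptic curves over Igusa curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Igusa curves; supersingular loci; affine Deligne--Lusztig varieties; Tate conjecture.}
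\subjclass[2020]{11G05, 11G18, 14G35}

\begin{abstract}
For every prime $p>3$ with $p\equiv 3 \pmod 4$, we prove that the universal elliptic curve over the Igusa curve of level $p$ has the $h(-p)$ independent points that the Birch and Swinnerton-Dyer conjecture predicts from Ulmer's computation of its $L$-function. The points come from the supersingular locus of a unitary Shimura fourfold with bad reduction.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
By the work of Rapoport and Zink \cite{RZ}, the supersingular locus of a Shimura variety of PEL type is built from closed affine Deligne--Lusztig varieties. The connected components of these varieties are now known. They were determined by Chen and Nie \cite{CN} for split groups, by Nie \cite{Ni} for unramified groups, and by Gleason, Lim and Xu \cite{GLX} for all $p$-adic groups.

One reason to study supersingular loci is that they supply cycles for the Tate conjecture. Tian and Xiao \cite{TX} and Xiao and Zhu \cite{XZ} take the irreducible components themselves as cycles. In this paper we use the supersingular locus differently. Over it the universal abelian scheme is isotrivial up to isogeny, so Tate's theorem produces sections. We extend these sections to the whole special fibre and restrict them to a curve of ordinary elliptic curves.

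\subsection{}
Let $p\ge5$ be a prime, let $k=\overline{\FF}_p$, and let $N\ge 1$ be prime to $p$. Let $\cc$ be the smooth affine curve over $\ZZ_p$ that classifies elliptic curves with an embedding of $\mu_{Np}$, and let $E\to\cc$ be the universal curve. Then $\cc(\CC)=\Gamma_1(Np)\backslash\mathfrak H$. The special fibre $I$ of $\cc$ is the ordinary part of the Igusa curve of level $p$ and tame level $N$.

In 1990 Ulmer \cite{U1,U2} expressed the $L$-function of $E$ over the Igusa curve through cusp forms of weight $3$. He found that, for $N=1$ and $p\equiv3\pmod 4$, the forms with complex multiplication by $\QQ(\sqrt{-p})$ force a zero at $s=1$ over $\FF_{p^2}(I)$. Its order is at least the class number $h(-p)$. The Birch and Swinnerton-Dyer conjecture therefore predicts $h(-p)$ independent points. Ulmer verified the conjecture in examples. An earlier example of such points, at primes of good reduction, is Shioda's modular K3 surface of level $4$ \cite{Shio2}.

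The points cannot be obtained by reducing sections from characteristic zero, where $E$ has only torsion sections \cite{Shio1}. We know of no construction in the literature for general $p$.

\subsection{}
Let $S^{\ram}\subseteq S_3(\Gamma_1(Np))$ be spanned by the forms $f(a\tau)$, where $f$ is a newform of level $N_f$ with $aN_f\mid Np$, and $f$ has complex multiplication by a field in which $p$ ramifies.

\begin{thm}\label{intro}
The rank of $E(k(I))$ is at least $\dim S^{\ram}$. If $N=1$ and $p\equiv 3\pmod 4$, then
$$\operatorname{rank}E(\FF_{p^2}(I))\ \ge\ h(-p).$$
\end{thm}

More precisely, we prove that the Tate classes attached to $S^{\ram}$ are spanned by classes of points. For $p\equiv1\pmod 4$ and $N=4$, the theorem gives $h(-4p)$ independent points. The case $N=1$ can be stated without modular curves.

\begin{cor}\label{hasse}
Let $p>3$ be a prime with $p\equiv3\pmod 4$, and let $F$ be a field containing $\FF_{p^2}$. Let $y^2=x^3+ax+b$ be an elliptic curve over $F$ whose $j$-invariant is transcendental over $\FF_p$. Let $H$ be the coefficient of $x^{p-1}$ in $(x^3+ax+b)^{(p-1)/2}$. Then the curve
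$$Hy^2=x^3+ax+b$$
has at least $h(-p)$ independent points over $F$.
\end{cor}

We do not prove the whole Birch and Swinnerton-Dyer conjecture for these curves. A form without complex multiplication might contribute a further zero at $s=1$, and our method neither excludes such a zero nor accounts for it. Whenever the order of vanishing over $\FF_{p^2}(I)$ is exactly $h(-p)$, Theorem \ref{intro} gives equality of the analytic and algebraic ranks, and the full conjecture follows by \cite{KT}.

\subsection{}
The proof has three steps. Let $K$ be an imaginary quadratic field in which $p$ ramifies. We use the Shimura variety of a unitary group of signature $(4,1)$ for $K$, which has bad reduction at $p$.

First, we extend the cohomology classes of CM forms from the modular curve to a cover of this fourfold. The extension is the Hessian of a Riemann theta function, in the spirit of the holomorphic one-forms of Kazhdan \cite{Kaz} and Shimura \cite{Shim}. Although the forms have level divisible by $p$, the cover has degree prime to $p$. It therefore extends over the smooth part of the special fibre.

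Second, we study the two non-supersingular Newton strata. Their Dieudonn\'e modules are points of closed affine Deligne--Lusztig varieties for $GL_5$ that are Hodge--Newton decomposable. It follows that the supersingular locus is reached by passing twice to an ample divisor.

Third, we extend sections from these ample divisors. This uses Grothendieck's Lefschetz theory \cite{SGA2} together with Frobenius, as in the work of Litt \cite{Li}. Signature $(4,1)$ is chosen so that both extensions take place in dimension at least three.

Section \ref{pre} contains general lemmas on sections of abelian schemes and introduces the fourfold. In Section \ref{main} we deduce Theorem \ref{intro} from Propositions \ref{tate} and \ref{theta}. The first is proved in Section \ref{ss}, and the second in the Appendix.

\section{Preliminaries}\label{pre}

\subsection{}
Fix a prime $\ell\ne p$ and isomorphisms $\Ql\cong\CC\cong\overline{\QQ}_p$. A variety is a reduced separated scheme of finite type over $k$. All abelian schemes are projective over their base. For an abelian scheme $A$ we put $V_A=T_\ell A\otimes\Ql$.

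Let $A$ be an abelian scheme over a variety $S$. Both are defined over some finite field, and $V_A$ is pure of weight $-1$. Let $H^1(S,V_A)^\T$ be the sum of the generalized eigenspaces of Frobenius whose eigenvalues are roots of unity. Let $c\mapsto c^\T$ be the projection onto it along the other generalized eigenspaces. This projection does not depend on the finite field. It commutes with pull-backs and with homomorphisms of abelian schemes. Kummer theory gives a map
$$\kappa: A(S)\otimes\Ql\longrightarrow H^1(S,V_A)^\T .$$

\begin{lem}\label{inj}
The map $\kappa$ is injective.
\end{lem}
\begin{proof}
By restriction to a dense open subset we may assume that $S$ is smooth, and then that it is connected. By the Lang--N\'eron theorem, $A(S)$ is an extension of a finitely generated group by a divisible torsion group. Hence $A(S)\otimes\QQ_\ell=(\varprojlim A(S)/\ell^r)\otimes\QQ$. Each $A(S)/\ell^r$ injects into $H^1(S,A[\ell^r])$.
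\end{proof}

\begin{lem}\label{desc}
Let $S'\to S$ be a proper surjection of varieties. Let $B$ be an abelian scheme or a finite \'etale scheme over $S$. Let $P':S'\to B$ be an $S$-morphism that is constant on each fibre of $S'(k)\to S(k)$. In the first case $p^rP'$ comes from $B(S)$ for some $r\ge0$. In the second case $P'$ comes from $B(S)$.
\end{lem}
\begin{proof}
The reduced image $G\subseteq B$ of $P'$ is proper over $S$, and $G(k)\to S(k)$ is bijective. So $G\to S$ is a finite universal homeomorphism. This settles the \'etale case.

In the abelian case, the $r$-th power of the absolute Frobenius of $S$ factors through $G$ for some $r$. This gives a section of $B^{(p^r)}$ over $S$. Its value at a $k$-point is the image of the value of $P'$ under the relative Frobenius $B\to B^{(p^r)}$. Its image under the Verschiebung $B^{(p^r)}\to B$ therefore pulls back to $p^rP'$.
\end{proof}

\begin{lem}\label{const}
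Let $A$ be an abelian scheme with supersingular fibres over a projective variety $Z$. Then $\kappa: A(Z)\otimes\Ql\to H^1(Z,V_A)^\T$ is bijective.
\end{lem}
\begin{proof}
Each geometric generic fibre of $A$ is isogenous to a power $B$ of a supersingular elliptic curve over $k$ \cite[Theorem 4.2]{O1}. Over a normal base, homomorphisms of abelian schemes extend from the generic points \cite[I.2.7]{FC}. By de Jong's theorem on alterations, there is thus a surjection $Z_0\to Z$, with $Z_0$ smooth and projective, over which $A$ is isogenous to the constant abelian scheme $B$.

On a component of $Z_0$ with Albanese variety $J$, the group $H^1(-,V_B)$ is $\operatorname{Hom}(V_J,V_B)$. By Tate's theorem \cite{Ta}, including the semisimplicity of Frobenius, its $\T$-part is $\operatorname{Hom}(J,B)\otimes\Ql$. So the lemma holds over $Z_0$.

Let $c\in H^1(Z,V_A)^\T$ and write $c|_{Z_0}=\kappa(P_0)$. By Lemma \ref{inj}, the two pull-backs of $P_0$ to $Z_1=(Z_0\times_ZZ_0)_\red$ agree. Hence $P_0$ is a linear combination of sections whose two pull-backs agree. By Lemma \ref{desc} it comes from some $P\in A(Z)\otimes\Ql$.

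The class $c-\kappa(P)$ lies in the kernel of $H^1(Z,V_A)\to H^1(Z_0,V_A)$. By cohomological descent this kernel is a subquotient of $H^0(Z_1,V_A)$, so it has weight $-1$. As $c-\kappa(P)$ has weight $0$, it vanishes.
\end{proof}

\subsection{}
The next lemma is a variant of the extension theorems of \cite{Li}.

\begin{lem}\label{ext}
Let $T$ be an irreducible projective variety of dimension at least $3$ that satisfies Serre's condition $S_2$. Let $D\subseteq T$ be an ample effective Cartier divisor. Let $\Omega\supseteq D$ be a Cohen--Macaulay open subset of $T$ such that $\Omega\setminus D$ is smooth.

(1) If $B\to\Omega$ is finite \'etale, every section over $D_\red$ extends to $\Omega$.

(2) If $B\to\Omega$ is an abelian scheme and $P\in B(D_\red)$, then $p^rP$ extends to $\Omega$ for some $r\ge 0$.
\end{lem}
\begin{proof}
We first extend the section to the formal completion $\widehat T$ of $T$ along $D$. In case (1) this is automatic. In case (2), let $D_j$ be the subscheme defined by $\co_T(-jD)$. The obstruction to lifting a section from $D_j$ to $D_{j+1}$ lies in
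$$H^1\bigl(D,\operatorname{Lie}B\otimes\co_T(-jD)|_D\bigr).$$
The scheme $D$ is Cohen--Macaulay of pure dimension at least $2$. By Serre duality and Serre vanishing, there is $j_0$ such that this group is zero for all $j\ge j_0$. For large $r$, the $r$-th power of the Frobenius of $D_{j_0}$ factors through $D_\red$. Pulling back $P$ gives a section of $B^{(p^r)}$ over $D_{j_0}$. Its image under the Verschiebung lifts $p^rP$, and it lifts further to $\widehat T$.

Next we algebraize. The local rings of $T$ have depth at least $2$ at closed points, and at least $3$ at closed points of $D$. So the effective Lefschetz condition holds \cite[XII, Corollaries 2.4 and 3.4]{SGA2}: vector bundles on $\widehat T$, and their sections, come from open neighbourhoods of $D$. Embed $B$ in some $\PP^n_\Omega$. The formal section is given by a line bundle with $n+1$ generating sections. It therefore comes from a section of $\PP^n$ over a neighbourhood of $D$. After shrinking the neighbourhood this section lands in $B$, because the equations of $B$ vanish on it formally.

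Finally, the section extends over the smooth variety $\Omega\setminus D$. This follows from normality in case (1), and from Weil's extension theorem in case (2).
\end{proof}

\subsection{}\label{spec}
We write $R$ for the ring of integers of a finite extension of $\QQ_p$ inside $\overline\QQ_p=\CC$, and we enlarge it when necessary. Let $A$ be an abelian scheme over a smooth $R$-scheme $\mathcal S$. By smooth base change, $H^1(\mathcal S_{\overline\ZZ_p},V_A)=H^1(\mathcal S_\CC,V_A)$. Restriction to the special fibre gives
$$\spe: H^1(\mathcal S_\CC,V_A)\longrightarrow H^1(\mathcal S_k,V_A).$$
This map is Galois equivariant and is functorial in $\mathcal S$ and in $A$. No properness is needed.

\subsection{}\label{model}
Let $K\subset\CC$ be an imaginary quadratic field of discriminant $-d$, where $p\mid d$. Put $\delta=i\sqrt d$. Let $m\ge3$ be prime to $p$, and assume that $\co_K\subseteq R$.

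Let $\cm$ be the moduli scheme over $R$ of principally polarized abelian fivefolds $A$ with a level $m$ structure and an action $\iota$ of $\co_K$, subject to the following conditions. The Rosati involution induces conjugation on $\co_K$. Each $a\in\co_K$ has characteristic polynomial $(X-a)^4(X-\bar a)$ on $\operatorname{Lie}A$. Finally, $\wedge^2(\iota(\delta)-\delta)=0$ on $\operatorname{Lie}A$.

The scheme $\cm$ is finite over the Siegel moduli scheme $\ca_{5,m}$. Let $\Sing\subseteq\cm_k$ be the locus where $\iota(\delta)$ kills $\operatorname{Lie}A$. We use the following results of Pappas and Kr\"amer; see also \cite[\S2.3]{BHKRY}.

\begin{prop}[\cite{Pa}, \cite{Kr}]\label{pappas}
The set $\Sing$ is finite, and $\cm\setminus\Sing$ is smooth over $R$ of relative dimension $4$. The special fibre $\cm_k$ is normal. Its blow-up in $\Sing$ is smooth, and the reduced exceptional divisor is smooth.
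\end{prop}

\subsection{}\label{ball}
Write the vectors of $W=\CC e_+\oplus\CC^3\oplus\CC e_-$ as $x=(x_+,x_0,x_-)$. Put
$$(x,y)=x_+\bar y_-+x_0\cdot\bar y_0+x_-\bar y_+,\qquad \langle x,y\rangle=\bigl((x,y)-(y,x)\bigr)/\delta,$$
where the dot is the standard bilinear form on $\CC^3$. The first form is Hermitian of signature $(4,1)$. The second is alternating, and it is unimodular on $\Lambda=\co_K^5$.

Let $\BB$ be the ball of negative lines in $W$. Each of them is spanned by a unique vector $v=(s,u,1)$. Let $J_v$ be the complex structure on $W$ that equals $i$ on $v^\perp$ and $-i$ on $\CC v$. Then $A_v=(W,J_v)/\Lambda$ is a principally polarized abelian fivefold with an action of $\co_K$.

Let $\Gamma$ be the principal congruence subgroup of level $m$ in the unitary group of $\Lambda$. Since $m\ge3$, it is torsion-free and its elements have determinant $1$. The family $A_v$ identifies $\Gamma\backslash\BB$ with a connected component of $\cm(\CC)$.

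Let $t>0$ be rational. Let $SL_2(\RR)$ act on $\CC e_+\oplus\CC e_-$ through the basis $\delta te_+,\,e_-$, and trivially on $\CC^3$. This action is unitary, because $(\delta te_+,e_-)$ is purely imaginary. The maps
$$v_t:\mathfrak H\to\BB,\quad \tau\mapsto(\delta t\tau,0,1),\qquad\qquad i_t:\QQ^2\to\Lambda\otimes\QQ,\quad\xi\mapsto(\delta t\xi_1,0,\xi_2)$$
are equivariant.

\section{Proof of the main result}\label{main}

We shall use two propositions. The first is proved in Section \ref{ss}.

\begin{prop}\label{tate}
Let $X$ be a connected component of $\cm_k$ that contains a point of $p$-rank $2$ and a point of $p$-rank $0$. Let $Y^\circ\to X\setminus\Sing$ be a connected finite \'etale Galois cover of degree prime to $p$. Then
$$\kappa:A(Y^\circ)\otimes\Ql\longrightarrow H^1(Y^\circ,V_A)^\T$$
is bijective.
\end{prop}

Put $\be(z)=e^{2\pi iz}$. For $\rho\in K$ and $t\in\QQ_{>0}$ define
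$$g_{\rho,t}(\tau)=\sum_{\beta\in\rho+\co_K}\bar\beta^{\,2}\,\be(t\beta\bar\beta\tau).$$
The second proposition is proved in the Appendix.

\begin{prop}\label{theta}
Let $M\geq 1$ be prime to $p$, let $\rho\in M^{-1}\co_K$, and take $m=8M^2$. There is a normal subgroup $\Gamma'\subseteq\Gamma$ of index dividing $8M^2$, and a closed $\Gamma'$-equivariant holomorphic one-form $\eta$ on $\BB$ with values in $W^*$, such that
$$(v_t^*\eta)(i_t\xi)=c_t\,g_{\rho,t}(\tau)\,(\xi_1-\tau\xi_2)\,d\tau$$
for every $t$, with a constant $c_t\neq0$.
\end{prop}

For a form $g$ of weight $3$, we write $[g]$ for the Eichler--Shimura class of $g(\tau)(\xi_1-\tau\xi_2)d\tau$. Its coefficient system is $H^1(E_\tau,\CC)$, which we identify with $V_E$ by the polarization. We do the same for $A$.

Call a subgroup $\Delta\subseteq\Gamma_1(Np)$ of finite index \emph{good} if, for some $R$, the cover $\Delta\backslash\mathfrak H\to\cc(\CC)$ extends to a finite \'etale cover $\cc_\Delta\to\cc_R$. The groups $\Gamma_1(Np)\cap\Gamma(N')$ with $p\nmid N'$ are good. So are finite intersections of good groups.

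For good $\Delta$, let $H^{\mathrm{alg}}(\Delta)$ be the space of classes $c\in H^1(\cc_{\Delta,\CC},V_E)$ such that $\spe(c)^\T$ lies in the image of $\kappa$. If $\Delta'\subseteq\Delta$ is also good, then $c$ lies in $H^{\mathrm{alg}}(\Delta)$ if and only if its pull-back lies in $H^{\mathrm{alg}}(\Delta')$. Indeed, $\kappa$ commutes with pull-backs and with traces for finite \'etale maps.

\begin{lem}\label{key}
Suppose that $p$ ramifies in $K$, that $\rho\in K$ is integral at $p$, and that $t$ is a $p$-adic unit. Then there is a good $\Delta$ such that $[g_{\rho,t}]$ and its complex conjugate lie in $H^{\mathrm{alg}}(\Delta)$.
\end{lem}
\begin{proof}
Choose $M$, $m$, $\Gamma'$ and $\eta$ as in Proposition \ref{theta}. Let $\mathcal X$ be the component of $\cm\setminus\Sing$ with complex fibre $\Gamma\backslash\BB$. The Galois cover $\Gamma'\backslash\BB\to\Gamma\backslash\BB$ has degree prime to $p$. By Abhyankar's lemma, after enlarging $R$ it is unramified at the generic points of $\mathcal X_k$. By purity of the branch locus it extends to a finite \'etale Galois cover $\mathcal Y\to\mathcal X$.

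In the basis $e_+,e_-$, the matrix $\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)\in SL_2(\ZZ)$ acts by
$$\begin{pmatrix}a&b\delta t\\ c/(\delta t)&a'\end{pmatrix}.$$
If $p\mid c$, this is integral at $p$. Hence $\Delta_0=\Gamma_1(Np)\cap\Gamma(N')$ maps into $\Gamma$ for a suitable $N'$ prime to $p$. So $v_t$ induces a morphism $\cc_{\Delta_0,\CC}\to\mathcal X_\CC$.

Give $\RR^2$ the complex coordinate $\xi_1-\tau\xi_2$. Then $i_t$ is complex linear for $J_{v_t(\tau)}$, as one sees from the coordinates \eqref{coord} in the Appendix. So a multiple of $i_t$ is a homomorphism $E\to A$ over $\cc_{\Delta_0,\CC}$. Using the action of $\co_K$, we see that over this curve
\begin{equation}\label{isog}
A\ \text{ is isogenous to }\ E^2\times(\CC/\co_K)^3 .
\end{equation}
Since $p$ ramifies in $K$, the curve $\CC/\co_K$ has good supersingular reduction over a sufficiently large $R$.

By \eqref{isog}, $A$ has good reduction of $p$-rank $2$ at the generic points of the special fibre of $\cc_{\Delta_0}$. Its additional structures extend to these points. The points of $\Sing$ are supersingular (Lemma \ref{types}). We thus obtain a morphism $\mathcal U_0\to\mathcal X$, where $\mathcal U_0\subseteq\cc_{\Delta_0}$ is the complement of finitely many closed points of the special fibre. The homomorphism $E\to A$ and the isogeny \eqref{isog} extend over $\mathcal U_0$.

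Let $\Delta\subseteq\Delta_0$ be the preimage of $\Gamma'$. Let $\mathcal U$ be the component of $\mathcal U_0\times_{\mathcal X}\mathcal Y$ with complex fibre $\Delta\backslash\mathfrak H$. By purity again, $\Delta$ is good, and $\mathcal U_k$ is a dense open subset of $\cc_{\Delta,k}$. The morphism $\mathcal U\to\mathcal Y$ and the dual $A\to E$ of the homomorphism above give a commutative square
$$\begin{array}{ccc}
H^1(\mathcal Y_\CC,V_A)&\xrightarrow{\ \phi\ }&H^1(\cc_{\Delta,\CC},V_E)\\[2pt]
\big\downarrow{\scriptstyle\spe}&&\big\downarrow{\scriptstyle\spe}\\[2pt]
H^1(\mathcal Y_k,V_A)&\longrightarrow&H^1(\mathcal U_k,V_E).
\end{array}$$

The function field of each component of $\mathcal U_k$ has a place where $E$ has potentially good supersingular reduction. By \eqref{isog}, the closure in $\cm_k$ of the image of this component contains a point of $p$-rank $0$. So Proposition \ref{tate} applies to every component of $\mathcal Y_k$ that meets the image of $\mathcal U_k$. Hence, for every $c$ in the image of $\phi$, the class $\spe(c)^\T$ lies in the image of $\kappa$ over $\mathcal U_k$.

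The same then holds over the smooth curve $\cc_{\Delta,k}$, because sections of $E$ extend to it and its $H^1$ injects into that of $\mathcal U_k$. So the image of $\phi$ lies in $H^{\mathrm{alg}}(\Delta)$.

We have $W^*\subseteq\operatorname{Hom}(\Lambda,\CC)=H^1(A_v,\CC)$. Thus $\eta$ defines a class in the source of $\phi$, and its image is a nonzero multiple of $[g_{\rho,t}]$. In singular cohomology $\phi$ is defined over $\QQ$. So its image also contains the complex conjugate of $[g_{\rho,t}]$.
\end{proof}

We recall the description of CM newforms \cite[\S\S3--4]{Ri}. A newform of weight $3$ with complex multiplication by $K$ has the form
$$f_\psi(\tau)=\sum_{\mathfrak a}\psi(\mathfrak a)\,\be(\mathrm N\mathfrak a\cdot\tau).$$
Here $\psi$ is a Hecke character of conductor $\mathfrak f$, and $\psi((\alpha))=\varphi(\alpha)\alpha^2$ for a character $\varphi$ modulo $\mathfrak f$. The level of $f_\psi$ is $d\cdot\mathrm N\mathfrak f$. Its character is the product of $\varphi|_\ZZ$ and the quadratic character of $K$.

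Suppose that $p\mid d$ and that the level divides $Np$. Then $\mathfrak f$ is prime to $p$, and the $p$-part of the character is the Legendre symbol.

Let $H^\ram\subseteq H^1(\cc_\CC,V_E)$ be spanned by the classes $[f]$ with $f\in S^\ram$ and by their complex conjugates. It has dimension $2\dim S^\ram$. It is the sum of those Hecke isotypic components of parabolic cohomology that have complex multiplication by a field ramified at $p$.

\begin{lem}\label{alg}
We have $H^\ram\subseteq H^{\mathrm{alg}}(\Gamma_1(Np))$.
\end{lem}
\begin{proof}
Let $f_\psi(a\tau)$ be one of the forms that span $S^\ram$. Then $p\nmid a$. Choose integral ideals $\mathfrak b$, prime to $p\mathfrak f$, that represent the ideal classes. Writing $\mathfrak a\mathfrak b=(\alpha)$, we express $f_\psi(a\tau)$ as a linear combination of the series
$$\sum_{\alpha\in\mathfrak b}\varphi(\alpha)\,\alpha^2\,\be(a\alpha\bar\alpha\tau/\mathrm N\mathfrak b),$$
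where $\varphi$ is extended by zero. Put $M=\mathrm N(\mathfrak{bf})$ and substitute $\alpha=M\bar\beta$. The series becomes a linear combination of the $g_{\rho,t}$ with $\rho\in M^{-1}\co_K$ and $t=aM^2/\mathrm N\mathfrak b$. Apply Lemma \ref{key} to each of these, pass to the intersection of the good subgroups that it provides, and descend to $\Gamma_1(Np)$.
\end{proof}

The next lemma is the cohomological form of Ulmer's count of zeros. We include a proof.

\begin{lem}\label{count}
The space $\spe(H^\ram)$ is contained in $H^1(I_k,V_E)^\T$, and its dimension is at least $\dim S^\ram$. If $N=1$, the only eigenvalue of the Frobenius of $\FF_p$ on it is $-1$.
\end{lem}
\begin{proof}
Consider the part of $H^\ram$ that belongs to one field $K$, and let $\mathfrak p$ be the prime of $K$ above $p$. By Deligne's construction \cite{De}, its constituents are the Galois representations of the forms $f_\psi$, twisted to have weight zero. These are induced from the $\ell$-adic characters of the $\psi$. So over $K$ they are unramified at $\mathfrak p$, and the geometric Frobenius at $\mathfrak p$ has the eigenvalues $\psi(\mathfrak p)/p$.

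Since $\mathfrak p^2=(p)$, we have $(\psi(\mathfrak p)/p)^2=\varphi(p)$, which is a root of unity. If $N=1$, then $\mathfrak f=1$ and $\mathfrak p=(\sqrt{-p})$, so $\psi(\mathfrak p)/p=-1$. The residue field of $\mathfrak p$ is $\FF_p$ and $\spe$ is equivariant. This proves the assertions on eigenvalues.

For the dimension, assume first that $N\ge4$. Over $\ZZ_p[\zeta_p]$, the curve $\cc$ is open in the moduli curve $\cc^\bal$ of balanced $\Gamma_1(p)$-structures (\cite[V.2]{DR}, \cite[13.11]{KM}). This curve is semistable. Its special fibre consists of two Igusa curves $I_1\supseteq I_k$ and $I_2$, which cross at the supersingular points. Its compactification is smooth along the cusps, where $V_E$ is tame. So there are exact sequences
\begin{gather*}
0\to H^1(\cc^\bal_k,V_E)\to H^1(\cc_\CC,V_E)\to\textstyle\bigoplus_xV_{E,x}(-1),\\
\textstyle\bigoplus_xV_{E,x}\to H^1(\cc^\bal_k,V_E)\to H^1(I_1,V_E)\oplus H^1(I_2,V_E),
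\end{gather*}
where $x$ runs over the supersingular points.

The diamond operators at $p$ fix each $x$ and the two branches through it, and $V_E$ comes from level $N$. So these operators act trivially on the two sums over $x$. The Atkin--Lehner automorphism $w$ at $p$ exchanges $I_1$ and $I_2$, and the universal $p$-isogeny identifies $w^*V_E$ with $V_E$. It follows that
$$c\longmapsto(\spe(c),\spe(w^*c))$$
is injective on the subspace where the diamond operators at $p$ act through the Legendre symbol. For $N\le3$ the same statement follows by pulling back to tame level $4N$.

The subspace in question contains $H^\ram$. Moreover $w^*$ preserves $H^\ram$, since it changes a system of Hecke eigenvalues only by a Dirichlet character. Therefore $2\dim\spe(H^\ram)\ge\dim H^\ram=2\dim S^\ram$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
By Lemmas \ref{alg} and \ref{count}, the space $\spe(H^\ram)$ lies in the image of $\kappa$. It therefore corresponds to a subspace
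$$\mathcal P\subseteq E(k(I))\otimes\Ql,\qquad \dim\mathcal P\ge\dim S^\ram .$$
This proves the first statement.

Let $N=1$ and $p\equiv3\pmod4$. The units of $\QQ(\sqrt{-p})$ are $\pm1$. So there are $h(-p)$ characters $\psi$ of conductor $1$ with $\psi((\alpha))=\alpha^2$, and they give distinct newforms of level $p$. Thus $\dim\mathcal P\ge h(-p)$.

By Lemma \ref{count}, the Frobenius of $\FF_{p^2}$ is unipotent on $\mathcal P$. It has finite order on the finitely generated group $E(k(I))$. So it fixes $\mathcal P$ pointwise, and $\mathcal P\subseteq E(\FF_{p^2}(I))\otimes\Ql$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hasse}]
Take $N=1$, and let $G_0\subseteq\FF_p^\times$ be the subgroup of squares. It has odd order, and it maps isomorphically to $\FF_p^\times/\pm1$, the Galois group of $\FF_{p^2}(I)$ over $\FF_{p^2}(j)$. The diamond action of $G_0$ descends $E$ to a curve $E_1$ over $\FF_{p^2}(j)$ with invariant $j$. The group $G_0$ acts trivially on $H^\ram$, hence on $\mathcal P$. So $E_1$ has rank at least $h(-p)$.

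The Hasse invariant of $E_1$ becomes a $(p-1)$-th power over $\FF_{p^2}(I)$. This extension has odd degree, so the Hasse invariant is already a square in $\FF_{p^2}(j)$. A quadratic twist by $c$ multiplies the Hasse invariant by $c^{(p-1)/2}$, which equals $c$ up to squares. Thus, for a given $j\in F$ transcendental over $\FF_p$, exactly one quadratic twist has square Hasse invariant. Both $E_1\otimes F$ and $Hy^2=x^3+ax+b$ have this property, so they are isomorphic.
\end{proof}

\section{Extension from the supersingular locus}\label{ss}

In this section we prove Proposition \ref{tate}.

\subsection{}
Let $G_{a,b}$ be the minimal isoclinic $p$-divisible group of dimension $a$ and codimension $b$. We need only the cases $a=1$ or $b=1$, where it is the unique isoclinic group with these invariants. Put
$$\mathbb G_1=(\QQ_p/\ZZ_p)^2\times G_{1,1}^3\times\mu_{p^\infty}^2,\qquad \mathbb G_2=G_{1,3}\times G_{1,1}\times G_{3,1}.$$

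\begin{lem}\label{types}
The points of $\Sing$ are supersingular. If $x\in\cm(k)$ is not supersingular, then $A_x[p^\infty]$ is isomorphic to $\mathbb G_1$ or to $\mathbb G_2$. In the second case, $A_x[p^\infty]$ with its $\co_K$-action and its polarization is independent of $x$, up to isomorphism and multiplication of the polarization by $\ZZ_p^\times$.
\end{lem}
\begin{proof}
The field $L=W(k)\otimes_{\ZZ_p}K_p$ is the completed maximal unramified extension of $K_p$. Its Frobenius $\sigma$ fixes the uniformizer $\delta$. The covariant Dieudonn\'e module $\MM$ of $A_x$ is a lattice in $L^5$, and $\operatorname{Lie}A_x=\MM/\mathsf V\MM$. Put $\Phi=\delta\mathsf V^{-1}=b\sigma$, where $b\in GL_5(L)$.

Since $\operatorname{Lie}A_x$ has dimension $5$, the lattices $\MM$ and $\Phi\MM$ have the same volume. Since $\iota(\delta)$ has rank at most one on $\operatorname{Lie}A_x$, the module $(\MM+\Phi\MM)/\MM$ has length at most one. In the notation of \cite{CN}, this says that
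$$\MM\in X(\lambda,b)_P,\qquad\lambda=(1,0,0,0,-1),\qquad P=GL_5(\co_L).$$
If $x\in\Sing$, then $\Phi\MM=\MM$, so $x$ is supersingular.

Let $\nu$ be the Newton point of $b$. Mazur's inequality gives $\nu\le\lambda$. The slopes of $A_x$ are the numbers $(1-\nu_j)/2$, so $\nu$ is symmetric about zero. As its break points are integral, $\nu$ is one of
$$0,\qquad (1,0,0,0,-1),\qquad(\tfrac12,\tfrac12,0,-\tfrac12,-\tfrac12).$$

The first case is the supersingular one. In the other two, $(\lambda,b)$ is Hodge--Newton decomposable for $GL_n\times GL_{5-2n}\times GL_n$, with $n=1$ and $n=2$ respectively. By the Hodge--Newton decomposition (\cite{Ka}, \cite{Ko}, \cite[Theorem 1]{Vi}), we have
$$\MM=\MM_+\oplus\MM_0\oplus\MM_-.$$
The summands are isoclinic, of ranks $n$, $5-2n$ and $n$. Moreover $\Phi\MM_0=\MM_0$, and the inclusions $\Phi\MM_+\subset\MM_+$ and $\MM_-\subset\Phi\MM_-$ have colength one.

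The module $\MM_0$ has a basis fixed by $\Phi$, so it gives $G_{1,1}^{5-2n}$. The modules $\MM_\pm$ give isoclinic groups of height $2n$ and dimension $n\mp1$. So $A_x[p^\infty]\cong\mathbb G_n$.

Let $n=2$. Then $\Phi$ is nilpotent on the plane $\MM_+/\delta\MM_+$. Comparing volumes gives $\Phi^2\MM_+=\delta\MM_+$. So $\MM_+$ has a basis fixed by $\delta^{-1}\Phi^2$. One of its members, say $y$, lies outside $\Phi\MM_+$, and then $y,\Phi y$ is a basis. Hence $(\MM_+,\Phi)$ is unique up to isomorphism.

The polarization identifies $\MM_-$ with the dual of $\MM_+$, and it restricts to a principal polarization of $\MM_0$. As $\MM_0$ has rank one, two such polarizations of $\MM_0$ differ by a unit of $K_p$ that is fixed by conjugation, that is, by an element of $\ZZ_p^\times$. This proves the last assertion.
\end{proof}

\begin{cor}\label{smooth}
The reduced Newton stratum $U\subseteq\cm_k$ on which $A[p^\infty]\cong\mathbb G_2$ is smooth.
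\end{cor}
\begin{proof}
We follow Oort's argument for central leaves \cite{O2}. Scaling the polarization does not change the deformation problem. By the Serre--Tate theorem and Lemma \ref{types}, the completed local ring of $\cm_k$ at $x\in U(k)$, with its $p$-divisible group, is therefore independent of $x$. So the completed local ring of $U$ at $x$ is independent of $x$. Since $U$ is generically smooth, it is smooth.
\end{proof}

\subsection{}
Let $X$ and $Y^\circ$ be as in Proposition \ref{tate}. Let $\widetilde X$ be the blow-up of $X$ in $X\cap\Sing$, and let $Y$ be the normalization of $\widetilde X$ in $Y^\circ$. By Proposition \ref{pappas}, $Y\to\widetilde X$ is a tame cover of a smooth variety that is \'etale outside a smooth divisor. By Abhyankar's lemma, $Y$ is smooth, and $Y\setminus Y^\circ$ is a smooth divisor or is empty.

Let $D\subseteq Y$ be the locus of $p$-rank $0$ and let $Z\subseteq D$ be the supersingular locus, both reduced. They are proper over $k$, because the $p$-rank $0$ locus of $\ca_{5,m}$ is proper \cite[Theorem 1.1]{O1}. By hypothesis, $D$ is neither empty nor equal to $Y$. We have $Y\setminus Y^\circ\subseteq Z$. So $D\setminus Z$ is \'etale over $U$, and it is smooth by Corollary \ref{smooth}.

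\begin{lem}\label{ample}
(1) There is a normal projective compactification $Y^*$ of $Y$ in which $D$ is the support of an ample effective Cartier divisor.

(2) If $T$ is an irreducible component of $D$ that is not contained in $Z$, then $T\cap Z$ is the support of an ample effective Cartier divisor on $T$.
\end{lem}
\begin{proof}
Let $\ca^*$ be the minimal compactification of $\ca_{5,m}\otimes k$, and let $\omega$ be its ample Hodge bundle. Let $X^*$ be the normalization, in the function field of $X$, of the closure of the image of $X$ in $\ca^*$. Since $X$ is normal and finite over $\ca_{5,m}$, it is the preimage of $\ca_{5,m}$ in $X^*$.

Blow up $X^*$ in $X\cap\Sing$, and let $Y^*$ be the normalization of the result in $Y^\circ$. Let $\mathcal E$ be the pull-back to $Y^*$ of the exceptional Cartier divisor. It is supported in $Z$, and $\omega^a(-\mathcal E)$ is ample on $Y^*$ for all large $a$.

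Let $\mathcal S_n\subseteq\ca_{5,m}\otimes k$ be the Ekedahl--Oort stratum on which $A[p]\cong\mathbb G_n[p]$. The groups $\mathbb G_n$ are minimal, so they are determined by their $p$-torsion \cite{O3}. By Lemma \ref{types}, the preimages of $\mathcal S_1$ and $\mathcal S_2$ in $Y$ are $Y\setminus D$ and $D\setminus Z$.

We use the generalized Hasse invariants of Boxer \cite[\S\S1.4--1.5]{Bo} and of Goldring and Koskivirta \cite{GK}. On the closure of $\mathcal S_n$ in $\ca^*$ there is a section of a positive power of $\omega$ whose non-vanishing locus meets $\ca_{5,m}$ exactly in $\mathcal S_n$. By pull-back we obtain a section $s_1$ on $Y^*$ and a section $s_2$ on $T$. The zero set of $s_2$ is $T\cap Z$. The zero set of $s_1$ is $D\sqcup D'$, where $D'$ is closed in $Y^*\setminus Y$.

Both sections vanish on the support of $\mathcal E$. For large $r$, the quotient of $s_n^r$ by an equation of $\mathcal E$ is therefore regular and has the same zero set as $s_n$. It is a section of an ample line bundle. This proves (2). An ample divisor on $Y^*$ is connected, and $D$ is closed and nonempty. So $D'$ is empty, which proves (1).
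\end{proof}

\begin{lem}\label{lef}
The restriction map $A(Y)\otimes\QQ\to A(Z)\otimes\QQ$ is surjective. The restriction map $H^1(Y,V_A)\to H^1(Z,V_A)$ is injective.
\end{lem}
\begin{proof}
Let $T_1,\dots,T_n$ be the components of $D$ that are not contained in $Z$. By Lemma \ref{ample}(1) they are divisors in the smooth fourfold $Y$. So they are projective Cohen--Macaulay threefolds. Since $D\setminus Z$ is smooth, the varieties $T_j\setminus Z$ are smooth and pairwise disjoint.

Let $P\in A(Z)$. At each of the following steps we multiply $P$ by a power of $p$. By Lemma \ref{ample}(2) and Lemma \ref{ext}(2), the section $P|_{T_j\cap Z}$ extends to $T_j$. By Lemma \ref{desc}, applied to $Z\sqcup T_1\sqcup\dots\sqcup T_n\to D$, these extensions glue with $P$ to a section over $D$. By Lemma \ref{ample}(1) and Lemma \ref{ext}(2), with $T=Y^*$ and $\Omega=Y$, this section extends to $Y$. This proves the first assertion.

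The same three steps, with Lemma \ref{ext}(1), show that an $A[\ell^r]$-torsor on $Y$ has a section if it has one over $Z$. So $H^1(Y,A[\ell^r])\to H^1(Z,A[\ell^r])$ is injective for all $r$. The second assertion follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tate}]
In the Gysin sequence
$$0\to H^1(Y,V_A)\to H^1(Y^\circ,V_A)\to H^0(Y\setminus Y^\circ,V_A)(-1)$$
the last term has weight $1$. So every class in $H^1(Y^\circ,V_A)^\T$ comes from a class $c\in H^1(Y,V_A)^\T$. By Lemma \ref{const}, $c|_Z=\kappa(P)$ for some $P\in A(Z)\otimes\Ql$. By Lemma \ref{lef}, $P$ is the restriction of some $\widetilde P\in A(Y)\otimes\Ql$. The class $c-\kappa(\widetilde P)$ vanishes on $Z$, so it is zero by the same lemma. Injectivity is Lemma \ref{inj}.
\end{proof}

\appendix
\section{}

We prove Proposition \ref{theta}, with the notation of \S\ref{ball}.

\subsection{}
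For $v=(s,u,1)\in\BB$, complex coordinates on $(W,J_v)$ are given by
\begin{equation}\label{coord}
w_+=x_+-sx_-,\qquad w_0=x_0-ux_-,\qquad w_-=(v,x)=\bar x_++u\cdot\bar x_0+s\bar x_- .
\end{equation}
The first two vanish on $\CC v$, and the third vanishes on $v^\perp$. For $v=v_t(\tau)$ and $x=i_t\xi$, we get $w_+=-w_-=\delta t(\xi_1-\tau\xi_2)$ and $w_0=0$.

Write $\co_K=\ZZ+\ZZ\tau_0$ with $\tau_0-\bar\tau_0=\delta$. Then $\Lambda$ is the direct sum of the Lagrangian sublattices
$$\Lambda'=\co_Ke_+\oplus\ZZ^3,\qquad\Lambda''=\tau_0\ZZ^3\oplus\co_Ke_- .$$
For $\lambda=(0,\tau_0n,\beta)\in\Lambda''\otimes\QQ$, let $B(\lambda,\cdot)$ be the $J_v$-linear form that agrees with $\langle\lambda,\cdot\rangle$ on $\Lambda'$. Evaluating on $\Lambda'$ verifies the first of the following formulas, and the second follows from it:
\begin{align*}
B(\lambda,x)&=n\cdot w_0+\bigl(\beta(w_--u\cdot w_0)-\bar\beta w_+\bigr)/\delta,\\
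B(\lambda,\lambda)&=\tau_0\,n\cdot n-2\beta\,n\cdot u+\bigl(2s\beta\bar\beta+\beta^2\,u\cdot u\bigr)/\delta .
\end{align*}
For a basis $(\lambda_j)$ of $\Lambda''$, the $z_j=B(\lambda_j,\cdot)$ are the normalized coordinates on $A_v$, and $\Pi=(B(\lambda_i,\lambda_j))$ is its period matrix. The change from the coordinates $w$ to the coordinates $z$ has determinant independent of $v$.

Let $q_v(x)={}^tz(\operatorname{Im}\Pi)^{-1}z$. This is the $J_v$-complex quadratic form whose restriction to $\Lambda'\otimes\RR$ is
$$\langle J_vx,x\rangle=\frac2{\sqrt d}\Bigl((x,x)-\frac{2|(v,x)|^2}{(v,v)}\Bigr)=\frac2{\sqrt d}\Bigl(w_0\cdot w_0-\frac{2w_-\bar w_-}{(v,v)}\Bigr).$$
The restriction of $\bar w_-$ to $\Lambda'\otimes\RR$ extends to a $J_v$-linear form. So $q_v-\frac{2}{\sqrt d}\,w_0\cdot w_0$ is divisible by $w_-$, and
\begin{equation}\label{quad}
\exp\bigl(\tfrac\pi2q_v(x)\bigr)=\be\bigl(w_0\cdot w_0/2\delta\bigr)\qquad\text{for }x\in v^\perp .
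\end{equation}

\subsection{}
Consider the theta function with characteristic
$$\theta(v,x)=\exp\bigl(\tfrac\pi2q_v(x)\bigr)\sum_{\lambda\in\rho e_-+\Lambda''}\be\bigl(\tfrac12B(\lambda,\lambda)+B(\lambda,x)\bigr).$$
Let $\gamma\in\Gamma$, and write $\gamma v=jv'$ with $v'=(s',u',1)$. We apply the theta transformation formula \cite[Theorem 8.6.1]{BL}. The characteristic has denominator $M$, and $\gamma\equiv1\pmod{2M}$, so $\gamma$ changes the characteristic only by integers. The factor $\exp(\frac\pi2q_v)$ cancels the exponential factor in the formula. We obtain
$$\theta(v',\gamma x)=\zeta\cdot d(\gamma,v)^{-1/2}\,\theta(v,x),\qquad \zeta^{8M^2}=1,$$
where $d(\gamma,v)$ is the determinant of $\gamma:(W,J_v)\to(W,J_{v'})$ in the normalized coordinates.

We may compute this determinant in the coordinates \eqref{coord}. The coordinate $w_-$ is multiplied by $j^{-1}$. The map $W/\CC v\to W/\CC v'$ has determinant $j^{-1}$, since $\det\gamma=1$. So $d(\gamma,v)=j^{-2}$, and
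\begin{equation}\label{auto}
\theta(v',\gamma x)=\varepsilon(\gamma)\,j\,\theta(v,x),\qquad\varepsilon(\gamma)^{8M^2}=1 .
\end{equation}
By continuity $\varepsilon(\gamma)$ does not depend on $v$. Since $j$ is a cocycle and $\theta\neq0$, the map $\varepsilon$ is a character. Let $\Gamma'$ be its kernel.

\subsection{}
Let $\Psi(v,x)=\theta(v,x^\perp)$, where $x^\perp$ is the orthogonal projection of $x$ to $v^\perp$. The coordinates of $x^\perp$ are $(w_+,w_0,0)$. Put $y=(s,u)\in\CC^4$ and $w=(w_+,w_0)\in\CC^4$. From \eqref{quad} and the formulas for $B$ we get
$$\Psi(v,x)=\sum_{\beta\in\rho+\co_K}F_\beta(w-\beta y),$$
where
$$F_\beta(w)=\be(-\bar\beta w_+/\delta)\,\vartheta(w_0),\qquad
\vartheta(w_0)=\be\Bigl(\frac{w_0\cdot w_0}{2\delta}\Bigr)\sum_{n\in\ZZ^3}\be\bigl(\tfrac12\tau_0\,n\cdot n+n\cdot w_0\bigr).$$
The series converges locally uniformly, so it may be differentiated term by term.

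Let $Q_v$ be the Hessian of $x\mapsto\Psi(v,x)$ at $x=0$. It is a symmetric bilinear form on $W$ with $Q_v(v,\cdot)=0$. Define
$$\eta(x)=Q_v(dv,x).$$
For $\gamma\in\Gamma'$, equation \eqref{auto} gives $Q_{v'}(\gamma x,\gamma x')=jQ_v(x,x')$. Also $dv'\equiv j^{-1}\gamma\,dv$ modulo $\CC v'$. Hence $\eta$ is $\Gamma'$-equivariant.

Number the coordinates of $\CC^4$ from $1$ to $4$, so that $y_1=s$. Then $w_b=x_b-y_bx_-$, and
$$\eta(x)=\sum_{a,b}Q_{ab}(y)\,(x_b-y_bx_-)\,dy_a,\qquad Q_{ab}(y)=\sum_\beta(\partial_a\partial_bF_\beta)(-\beta y).$$
The matrix $Q_{ab}$ is symmetric, and
$$\partial Q_{ab}/\partial y_c=-\sum_\beta\beta\,(\partial_a\partial_b\partial_cF_\beta)(-\beta y)$$
is symmetric in $a,b,c$. Therefore $d\eta=0$.

Finally, let $v=v_t(\tau)$ and $x=i_t\xi$. Only the term $a=b=1$ contributes, and
$$Q_{11}(\delta t\tau,0)=(2\pi i/\delta)^2\,\vartheta(0)\,g_{\rho,t}(\tau).$$
Hence
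$$(v_t^*\eta)(i_t\xi)=(2\pi it)^2\,\vartheta(0)\,g_{\rho,t}(\tau)\,(\xi_1-\tau\xi_2)\,d\tau .$$
The number $\vartheta(0)=\bigl(\sum_{n\in\ZZ}\be(\tau_0n^2/2)\bigr)^3$ is nonzero by Jacobi's product formula. This proves Proposition \ref{theta}.

\end{document}
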